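# Absolutely continuous spectrum for random potentials decaying more slowly than |x|^(−1/2)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Schrödinger operator on $\mathbb Z^d$ with independent random potential $\kappa|x|^{-\alpha}\omega_x$. For $d=1$, absolutely continuous spectrum is present if $\alpha>1/2$ and absent if $\alpha<1/2$. We show that $1/2$ is not the threshold in any dimension $d\ge2$. For symmetric bounded or Gaussian laws, every $\kappa>0$ and $4/9<\alpha<1/2$, the absolutely continuous part is almost surely unitarily equivalent to the free Laplacian. If the laws have densities, the spectrum in $[-2d,2d]$ is purely absolutely continuous.

## 1. The problem and the result

On $\ell^2(\mathbb Z^d)$ let
$$H=H_0+V,\qquad (H_0u)(x)=\sum_{|y-x|=1}u(y),\qquad V(x)=\kappa\max(1,|x|)^{-\alpha}\omega_x,$$
where $|x|$ is the Euclidean norm. The $\omega_x$ are independent real random variables with mean $0$ and variance $1$. They are either uniformly bounded or all Gaussian.

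### Previous results

- For $d=1$, the spectrum inside the band is purely absolutely continuous (a.c.) if $\alpha>1/2$. For regular laws it is pure point if $\alpha<1/2$ [DSS, KLS].
- On strips, square-summable randomness was treated by Froese, Hasler and Spitzer [FHS] and by González and Sadel [GS].
- Bourgain [B1] proved a.c. spectrum on $\mathbb Z^2$ for $\alpha>1/2$. See [DK] for related results in other dimensions and in the continuum. To my knowledge, this is the best previous range of positive exponents in any dimension.
- For $d\ge5$ and small $\kappa$, Bourgain [B2] ($\alpha>1/3$) and Liu, Shi and Zhang [LSZ] ($\alpha>1/4$) constructed a bounded extended solution at the band edge, after adding a deterministic counterterm. These results concern one energy and do not give a.c. spectrum.
- For $\alpha=0$ and the uniform law, two recent preprints [O] assert an interval of a.c. spectrum at weak disorder for $d\ge3$, and pure point spectrum at every disorder for $d=2$. Their theorems do not cover decaying potentials.

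This leaves the question of whether a.c. spectrum survives for some $0<\alpha<1/2$ when $d\ge2$. We answer it affirmatively.

**Theorem 1.** Let $\alpha_*=4/9$ if $\mathbb E\omega_x^3=0$ for all $x$, and $\alpha_*=6/13$ otherwise. Let $d\ge2$, $\kappa>0$ and $\alpha_*<\alpha<1/2$. Then almost surely:

1. The a.c. part of $H$ is unitarily equivalent to $H_0$. In particular $\sigma_{\rm ac}(H)=[-2d,2d]$, with infinite multiplicity.
2. If every $\omega_x$ has a density, the spectrum of $H$ in $[-2d,2d]$ is purely a.c.

Part 1 includes Bernoulli potentials. No small coupling or counterterm is needed. I do not treat $0<\alpha\le\alpha_*$ or the single value $\alpha=1/2$, and I do not expect $\alpha_*$ to be optimal.

### Method

In outline, our scheme resembles that of [GS]. First discard a finite piece of the potential, so that the rest is small. Next, use independence to bound a fixed moment associated with a Schur complement, uniformly in the volume. Finally, apply Fubini and Fatou and restore the finite piece.

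In [GS] the second-order terms in the moment bound are summable. Here they are not, because the mean free path $|x|^{2\alpha}$ is much shorter than $|x|$. We sum them exactly by replacing the $\omega_x$ with free semicircular variables. The resulting model is governed by a random walk, which is transient for $d\ge2$ (§3–4). We return to the true model by the interpolation of Bandeira, Boedihardjo and van Handel [BBH] (§5–6). For quantum diffusion on long finite time scales, by a different method, see [BDH].

## 2. Reduction to a Green function estimate

Put $\theta=1-2\alpha\in(0,1/9)$. Fix $0<\varepsilon\le10^{-3}$, depending only on $\alpha$ and small enough for (11) below. Fix a smooth convex function $h$ on $[0,\infty)$ with $h=1$ near $0$ and $h(t)=t$ for $t\ge2$. Then $0\le th'(t)\le h(t)$.

For a large integer $R$, set $\tilde R=R^{2-\varepsilon}$ and
$$r(x)=Rh(|x|/R),\qquad \rho(r)=\kappa^2\Big(\frac{r^2}{\tilde R\,h(r/\tilde R)}\Big)^{\theta},\qquad s(r)=\frac{\rho(r)}r .$$
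Functions of $r$ are also regarded as functions of $x$ and as multiplication operators. For $r\ge R$,
$$cr^{\theta\varepsilon}\le\rho\le Cr^\theta,\qquad \theta\le r\rho'/\rho\le2\theta,\qquad \rho(R)=\kappa^2R^{\theta\varepsilon}.\tag{1}$$
Each $g\in\{r,\rho,s\}$ satisfies $|\partial_x^jg|\le C_jg\,r^{-|j|}$. Also $s=\kappa^2|x|^{-2\alpha}$ for $|x|\ge2\tilde R$. Hence
$$H^R=H_0+s^{1/2}\omega$$
is a finite-rank perturbation of $H$. Write $G^R(z)=(H^R-z)^{-1}$ and $G_0(z)=(H_0-z)^{-1}$.

**Proposition 2.** Fix $E\in(-2d,2d)\setminus2\mathbb Z$ and $x_0,y_0\in\mathbb Z^d$. For all large $R$, uniformly in $z=E+i\eta$ with $0<\eta\le1$,
$$\mathbb P\big(|G^R(z)_{x_0y_0}-G_0(z)_{x_0y_0}|>CR^{-\varepsilon}\big)\le CR^{-\varepsilon}.$$

*Proof of Theorem 1.* For a self-adjoint operator $A$ on $\ell^2(\mathbb Z^d)$, the multiplicity of its a.c. part at almost every $E$ is
$$\mathfrak n_A(E)=\sup_{B\text{ finite}}\operatorname{rank}\,\operatorname{Im}\big[1_B(A-E-i0)^{-1}1_B\big].$$
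The symbol of $H_0$ is $e(\xi)=2\sum_j\cos\xi_j$. For $A=H_0$, the matrices above are Gram matrices of exponentials on the hypersurface $\{e=E\}$. Since $d\ge2$, this gives $\mathfrak n_{H_0}=\infty$ on the band.

By the Kato–Rosenblum theorem and Fubini, the following holds for almost every $E$ in the band. Almost surely, all boundary values $G^R(E+i0)_{xy}$ exist and $\mathfrak n_{H^R}(E)=\mathfrak n_H(E)$ for all large $R$.

Fix such an $E$. By Fatou's lemma, Proposition 2 holds at $\eta=0$. Rank is lower semicontinuous, so for every $l$,
$$\mathbb P(\mathfrak n_H(E)\ge l)=\mathbb P(\mathfrak n_{H^R}(E)\ge l)\longrightarrow1\qquad(R\to\infty).$$
Thus, almost surely, $\mathfrak n_H=\infty$ almost everywhere on $[-2d,2d]$. Since $V$ is almost surely compact, there is no a.c. spectrum elsewhere. This proves part 1.

For part 2 we use a theorem of Jakšić and Last [JL, Corollaries 1.1.1 and 1.1.3]. Suppose the $V(x)$ are independent with densities, and a deterministic Borel set is almost surely an essential support of the a.c. spectrum of $H_0+V$. Then almost surely that set carries no singular spectral measure. Apply this to $[-2d,2d]$. ∎

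The rest of the paper proves Proposition 2. Throughout, $R$ is large. Constants never depend on $R$, $\eta$ or the volume $\Lambda$ introduced below. Inner products are linear in the second argument.

## 3. The damped resolvent

Let $m=G_0(z)_{00}$ and $\mu=\operatorname{Im}m$. Since $E$ is a regular value of $e$, the spectral measures of $H_0$ have smooth densities near $E$. So each $G_0(E+i\eta)_{xy}$ is Lipschitz in $\eta\in(0,2]$, and $c\le\mu\le|m|\le C$.

For $0\le t\le1$ define
$$\Sigma=s\,(m+ir^{-1/3}),\qquad M_t=(H_0-z-it-\Sigma)^{-1},\qquad \gamma=\eta+t+\operatorname{Im}\Sigma .$$
Write $M=M_0$. We have $\gamma\ge cs$ and $|\Sigma|\le Cs$. Since $M_t$ is complex symmetric, norm bounds for $M_t$ also hold for $M_t^*$.

Call a positive function $g$ *slow* if $|g(y)/g(x)-1|\le C/r(x)$ for neighbouring $x,y$. For operators, $O(g)$ denotes an operator of bounded range whose entries in row $x$ are at most $Cg(x)$ in modulus.

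For $n\in\{R,2R,4R,\dots\}$ let
$$S_n=\{x:n\le r(x)<2n\},\qquad s_n=s(n),\qquad q_n=|H_0-E-is_n|^{-1}.$$
Put $|\phi|_n=\|q_n^{1/2}1_{S_n}\phi\|$. In the spirit of [B1], for $g=g(r)$ define the Hilbert norms
$$\|\phi\|_{X(g)}^2=\sum_ng(n)^2|\phi|_n^2,\qquad \|\phi\|_{Y(g)}=\|gs^{-1/2}\phi\|.$$
We use them only when $|rg'|\le g/2$. Since $q_n\le s_n^{-1}$ and $(q_n)_{xx}\le C\log n$,
$$\|\phi\|_{X(g)}\le C\|\phi\|_{Y(g)},\qquad \|\delta_x\|_{X(g)}^2\le Cg(x)^2\log r(x).\tag{2}$$

**Lemma 3.** Let $g$ be slow, and let $\phi,\phi'$ decay exponentially.

(a) $\|g\gamma^{1/2}M_t\phi\|\le2\|g\gamma^{-1/2}\phi\|$.

(b) If $g=g(r)$ and $|rg'|\le g/2$, then $|\langle\phi',M_t\phi\rangle|\le C\|\phi'\|_{X(1/g)}\|\phi\|_{X(g)}$.

(c) $\|g\gamma^{1/2}M_t\delta_x\|^2\le Cg(x)^2\log r(x)$. For bounded $|x-y|$, also $|(M_t)_{xy}|\le C\log r(x)$.

*Proof.* Since $\eta>0$, the vector $u=M_t\phi$ decays exponentially. We have
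$$\operatorname{Im}\langle g^2\phi,u\rangle=\|g\gamma^{1/2}u\|^2+\operatorname{Im}\langle H_0u,g^2u\rangle .$$
The last term is at most $C\|gr^{-1/2}u\|^2$ in modulus, because $[H_0,g^2]=O(g^2/r)$. As $r\gamma\ge c\rho$ is large,
$$\|g\gamma^{1/2}u\|^2\le2|\langle g^2\phi,u\rangle|.\tag{3}$$
This gives (a).

For (b), let $\phi,\phi'$ be supported in $S_n,S_{n'}$. Choose a cutoff $\chi$ equal to $1$ on $S_{n'}$, supported where $r\asymp n'$, with gradient $O(1/n')$. Arrange that $\chi=1$ on $S_n$ if $n/n'\in[\frac12,2]$, and $\chi=0$ on $S_n$ otherwise. Then
$$(H_0-z-it-is_{n'})\chi u=\chi\phi+\psi,\qquad \psi=[H_0,\chi]u+(\Sigma-is_{n'})\chi u,$$
and $\|\psi\|\le Cs_{n'}^{1/2}\|1_{r\asymp n'}\gamma^{1/2}u\|$. The inverse of the operator on the left is a function of $H_0$ with modulus at most $q_{n'}$. Therefore
$$|\langle\phi',u\rangle|\le C|\phi'|_{n'}\Big(1_{n/n'\in[1/2,2]}\,|\phi|_n+\|1_{r\asymp n'}\gamma^{1/2}u\|\Big).\tag{4}$$

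Take $\phi'=\phi$ and use (3) with weight $1$. This gives $|\langle\phi,u\rangle|\le C|\phi|_n^2$. Now use (3) with the weight $\max(1,n/r,r/2n)$, which equals $1$ on $S_n$. Then (4) yields
$$|\langle\phi',M_t\phi\rangle|\le C\min(n/n',n'/n)\,|\phi'|_{n'}|\phi|_n .$$
Schur's test gives (b). Part (c) follows from (b), (2) and (3). ∎

Let $X_j$ be multiplication by $x_j$, and let $J_j=\frac i2[H_0,X_j]$. This is the Fourier multiplier $-\sin\xi_j$.

**Lemma 4.** For bounded $|x-y|$, we have $|M_{xy}-G_0(z)_{xy}|\le Cr(x)^{-2/5}$.

*Proof.* Let $\Pi(t)=\prod_{l=0}^d(t-2d+4l)$. As a polynomial in the $\cos\xi_j$, the function $\Pi(e(\xi))$ vanishes on $\{\pm1\}^d$. It therefore lies in the ideal generated by the $\sin^2\xi_j$. Since $\Pi(E)\ne0$, there are finite-range convolution operators $P_j$ with
$$1=P_0(H_0-E)+\sum_jP_jJ_j.$$
Inserting this between two copies of $M_t$ gives
$$M_t^2=M_tP_0+M_tP_0(i\eta+it+\Sigma)M_t+\sum_j\big(P_jM_tJ_jM_t+M_t[\Sigma,P_j]M_tJ_jM_t\big).$$
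We have $M_tJ_jM_t=\frac i2[X_j,M_t]$. So by Lemma 3(c), the $(x,y)$ entries of the first three terms are $O(\log r(x))$.

Since $[\Sigma,P_j]=O(\gamma/r)$, Lemma 3(a) bounds the entry of the last term by
$$C\|\gamma^{1/2}M_t^*\delta_x\|\,\|r^{-1}\gamma^{-1/2}M_t\delta_y\|\le C\log r(x).$$
Here we used $r\gamma\ge1$. As $\partial_tM_t=iM_t^2$, we get $|(M_t-M)_{xy}|\le Ct\log r(x)$.

Next, $M_t-G_0(z+it)=G_0(z+it)\Sigma M_t$. We have $\|G_0(z+it)^*\delta_x\|\le Ct^{-1/2}$, and Lemma 3(c) gives $\|\Sigma M_t\delta_y\|\le Ct^{-1/2}s(x)\log r(x)$. Altogether
$$|M_{xy}-G_0(z)_{xy}|\le C\big(t+s(x)/t\big)\log r(x).$$
Take $t=s(x)^{1/2}\le Cr(x)^{-\alpha}$ and use $\alpha>2/5$. ∎

From now on $t=0$ in $\gamma$. Let $f$ be the radial function on $\mathbb R^d$ with $\nabla f=-r^{-2-2\varepsilon}x$ and $f(\infty)=0$. Then $f\asymp r^{-2\varepsilon}$. The next lemma says that $f$ is strictly superharmonic for the kernel $|M_{yx}|^2s(y)$.

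**Lemma 5.** For all $x$,
$$\|(sf)^{1/2}M\delta_x\|^2\le f(x)\big(1-c\rho(x)^{-2}\big).$$

*Proof.* We use a perturbed test function, as in the diffusion approximation of kinetic theory. Put
$$\Gamma=\mu s,\qquad a_j=\Gamma^{-1}\partial_jf,\qquad a_{jl}=\Gamma^{-1}\partial_la_j,$$
$$F=\operatorname{Re}\Big(f+\sum_ja_jJ_j+\sum_{j,l}a_{jl}J_jJ_l\Big),$$
where $\operatorname{Re}A=(A+A^*)/2$. We have $a_j=O(f/\rho)$ and $a_{jl}=O(f/\rho^2)$, and each derivative gains a factor $1/r$. In particular $F\ge0$.

For $u=M\delta_x$, the equation $(H_0-z-\Sigma)u=\delta_x$ gives
$$\operatorname{Im}(FM)_{xx}=\big\langle u,\big(-\tfrac i2[H_0,F]+\eta F+\operatorname{Im}(F\Sigma)\big)u\big\rangle.\tag{5}$$
Taylor's formula gives $\frac i2[H_0,g]=\sum_l(\partial_lg)J_l$, up to second derivatives of $g$. Set
$$\nu=\rho^{-3}+r^{-1/3},\qquad Z=\operatorname{Re}\Big(\sum_j(\partial_jf)J_j+\sum_{j,l}(\partial_la_j)J_jJ_l\Big).$$
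Then
$$\tfrac i2[H_0,F]=Z+O(sf\nu),\qquad \operatorname{Im}(F\Sigma)=\Gamma f+Z+O(sf\nu).$$
The two copies of $Z$ cancel in (5). By Lemma 3(c), the right side of (5) is at least
$$\mu\|(sf)^{1/2}u\|^2-C(f\nu\log r)(x).$$

For the left side we use Lemma 4. By lattice symmetry, $(J_jG_0)_{00}=0$ and $\operatorname{Im}(J_jJ_lG_0)_{00}=\mu_2\delta_{jl}$ with $\mu_2\ge c$. Hence the left side equals
$$\mu f(x)+\mu_2\sum_ja_{jj}(x)+O\big(f(x)\nu(x)\big).$$

We have $s^{-1}\nabla f=-\beta(r)x$ with $\beta=r^{-1-2\varepsilon}/\rho$. By (1) and $0\le x\cdot\nabla r\le r$,
$$\operatorname{div}(s^{-1}\nabla f)\le-(d-1-2\varepsilon-2\theta)\beta\le-\beta/2 .$$
This step uses $d\ge2$. It follows that $\sum_ja_{jj}\le-cf\rho^{-2}$. Finally, (1) gives $\rho^2\nu\log r\to0$ uniformly as $R\to\infty$, so the errors can be absorbed. ∎

## 4. The Schur complement and its free model

Let $\Lambda\ni x_0,y_0$ be finite, and let $M_\Lambda$ be the compression of $M$ to $\ell^2(\Lambda)$. It is invertible because $\operatorname{Im}M>0$. Its inverse is the Schur complement of $H_0-z-\Sigma$ obtained by eliminating $\Lambda^c$. By the resolvent identity,
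$$G_\Lambda=(M_\Lambda^{-1}+\Sigma+s^{1/2}\omega)^{-1}$$
is the compression of $(H_0-z+1_\Lambda s^{1/2}\omega-1_{\Lambda^c}\Sigma)^{-1}$. Almost surely, the latter converges in norm to $G^R(z)$ as $\Lambda\uparrow\mathbb Z^d$. So it suffices to prove Proposition 2 for $G_\Lambda$, uniformly in $\Lambda$.

Let $\mathcal F$ be the full Fock space over $\mathbb C^\Lambda$, with vacuum $\Omega$ and creation operators $\ell_x$. They satisfy $\ell_x^*\ell_y=\delta_{xy}$ and $\ell_x^*\Omega=0$. The operators $\ell_x+\ell_x^*$ form a free semicircular family. The state $\varphi=\langle\Omega,\cdot\,\Omega\rangle$ is a trace on the algebra they generate.

On $\ell^2(\Lambda)\otimes\mathcal F$ put
$$L=\sum_{x\in\Lambda}s(x)^{1/2}\,\delta_x\delta_x^*\otimes\ell_x .$$
For an operator $A$ on the first factor, $L^*AL=1_\Lambda s\operatorname{diag}A$. The norms $X(g),Y(g)$ and the bounds between them extend to $\mathcal F$-valued functions by tensoring.

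Let $g_j=\rho r^{j\varepsilon}$. Let $Q_j$ be the positive matrix on $\ell^2(\Lambda)$ defined by $\langle\phi,Q_j\phi\rangle=\|\phi\|^2_{X(g_j)}$.

**Proposition 6.** The inverse $G_{\rm fr}=(M_\Lambda^{-1}+\Sigma+L+L^*)^{-1}$ exists, and
$$\|Q_2^{-1/2}G_{\rm fr}Q_2^{-1/2}\|\le C,\qquad \big|\varphi\big((G_{\rm fr})_{x_0y_0}\big)-G_0(z)_{x_0y_0}\big|\le CR^{-\varepsilon}.$$

*Proof.* We use a factorization familiar in free probability (compare [Le]):
$$M_\Lambda^{-1}+\Sigma+L+L^*=(1+L^*M_\Lambda)M_\Lambda^{-1}(1+M_\Lambda L)+\mathcal E .\tag{6}$$
Here $\mathcal E=\Sigma-s\operatorname{diag}M$, which is $O(sr^{-1/3})$ by Lemma 4.

*Step 1: inverting the factors.* Let $w=sf$. Lemma 5 gives
$$\|w^{1/2}M_\Lambda Lu\|^2\le\|w^{1/2}u\|^2-c\|w^{1/2}\rho^{-1}u\|^2 .$$
Since $\Lambda$ is finite, $M_\Lambda L$ is a strict contraction in this weighted norm. So $1+M_\Lambda L$ is invertible. With $\psi=u+M_\Lambda Lu$,
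$$c\|w^{1/2}\rho^{-1}u\|^2\le\|w^{1/2}u\|^2-\|w^{1/2}(\psi-u)\|^2\le2|\langle u,w\psi\rangle| .$$
Hence $\|w^{1/2}\rho^{-1}u\|\le C\|w^{1/2}\rho\psi\|$. The same holds with $M^*$ in place of $M$.

For given $\phi,\phi'$ write
$$v=(1+L^*M_\Lambda)^{-1}\phi,\qquad v'=(1+L^*M_\Lambda^*)^{-1}\phi'.$$
Taking adjoints and using $f\asymp r^{-2\varepsilon}$, we obtain
$$\|v\|_{Y(1/\rho)}\le C\|\phi\|_{Y(g_1)},\qquad \|v'\|_{Y(1/\rho)}\le C\|\phi'\|_{Y(g_1)}.\tag{7}$$
Let $\tilde G$ be the inverse of the product in (6). Then $\langle\phi',\tilde G\phi\rangle=\langle v',Mv\rangle$.

*Step 2: a bound in $Y(g_1)$.* We claim that
$$|\langle v',Mv\rangle|\le C\|\phi'\|_{Y(g_1)}\|\phi\|_{Y(g_1)}.\tag{8}$$
Normalize both norms on the right to $1$. Work in $\ell^2(\mathbb Z^d)\otimes\mathcal F$, and let a hat denote multiplication by $\gamma^{-1/2}$. By (7) and $\gamma\ge cs$, the inner product of $\hat\phi$ or $\hat\phi'$ with any of $\hat\phi,\hat\phi',\hat v,\hat v'$ is bounded.

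The identities $M-M^*=2iM\gamma M^*=2iM^*\gamma M$ show that
$$U=1+2i\gamma^{1/2}M\gamma^{1/2}$$
is unitary. They also show that $T=\gamma^{1/2}M^*L\gamma^{-1/2}$ satisfies
$$UT=\gamma^{1/2}ML\gamma^{-1/2},\qquad T^*T=1_\Lambda\gamma^{-1}s\operatorname{diag}(\operatorname{Im}M)\le1 .$$
The last inequality follows from Lemma 4, and is the reason for the term $ir^{-1/3}$ in $\Sigma$. Thus $D=1-TT^*\ge0$.

The definitions of $v,v'$ read $T^*\hat v=\hat\phi-\hat v$ and $T^*U^*\hat v'=\hat\phi'-\hat v'$. Hence
$$2i\langle v',Mv\rangle=\langle\hat v',(U-1)\hat v\rangle=\langle U^*\hat v',D\hat v\rangle+\langle\hat\phi',\hat\phi\rangle-\langle\hat\phi',\hat v\rangle-\langle\hat v',\hat\phi\rangle .$$
Moreover,
$$\langle\hat v,D\hat v\rangle=\|\hat v\|^2-\|\hat\phi-\hat v\|^2\le2|\langle\hat\phi,\hat v\rangle|\le C,$$
and likewise $\langle U^*\hat v',DU^*\hat v'\rangle\le C$. Cauchy–Schwarz for the form $D$ proves (8).

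*Step 3: a bound in $X(g_2)$.* By (2),
$$\|Lu\|_{X(1/g_2)}^2=\sum_xs(x)\|\delta_x\|^2_{X(1/g_2)}\|u(x)\|^2\le C\|g_1^{-1}s^{1/2}u\|^2 .$$
Lemma 3(b) and duality then give $\|L^*M\phi\|_{Y(g_1)}\le C\|\phi\|_{X(g_2)}$.

Let $\phi,\phi'$ be unit vectors in $X(g_2)$. Write $v=\phi+v_1$, where $v_1=-(1+L^*M_\Lambda)^{-1}L^*M\phi$, and similarly $v'=\phi'+v_1'$. By (8), $\langle v_1',Mv_1\rangle$ is bounded. By (7) and (2), $v_1$ and $v_1'$ are bounded in $X(1/\rho)$. So Lemma 3(b) bounds the other three terms of $\langle v',Mv\rangle$. Thus
$$\|Q_2^{-1/2}\tilde GQ_2^{-1/2}\|\le C.$$

*Step 4: the error term.* By (1) and (2),
$$\|Q_2^{1/2}\mathcal EQ_2^{1/2}\|\le C\sup g_2^2r^{-1/3}\le CR^{-1/10}.$$
A Neumann series shows that $G_{\rm fr}$ exists and that
$$\|Q_2^{-1/2}(G_{\rm fr}-\tilde G)Q_2^{-1/2}\|\le CR^{-1/10}.$$
Since $L^*$ annihilates $\ell^2(\Lambda)\otimes\Omega$, we have $\varphi(\tilde G_{x_0y_0})=M_{x_0y_0}$. Finally, (1) and (2) give
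$$(Q_2)_{xx}\le(Q_3)_{xx}\le R^{7\varepsilon}\qquad(x\in S_R).\tag{9}$$
The second assertion now follows from Lemma 4. ∎

## 5. A three-resolvent integral

Power-saving bounds for integrals of the following type are standard in kinetic theory; see [Lu]. We need only one regular energy, where the bound is logarithmic.

**Lemma 7.** For $0<\beta\le\frac12$ let $q(\xi)=|e(\xi)-E-i\beta|^{-1}$ on $\mathbb T^d$. Then
$$\|q*q*q\|_\infty\le C\log^4(1/\beta).$$

*Proof.* Let $\mathcal S=\{e=E\}$. For $\xi\in\mathcal S$ put $c_j=\cos\xi_j$ and $t_j=\sin\xi_j$. Let $B_\xi$ be the restriction of the quadratic form $\sum_jc_ju_j^2$ to the tangent space $t^\perp$. We first prove two facts.

(i) $B_\xi\ne0$.

(ii) Suppose $\xi,\xi'\in\mathcal S$ have the same tangent space, and $B_\xi,B_{\xi'}$ are proportional and of rank one. Then $\xi'=\pm\xi$.

Suppose first that $t$ has at least three nonzero coordinates. If a diagonal form $\sum_ja_ju_j^2$ vanishes on $t^\perp$, then $a_jt_l^2+a_lt_j^2=0$ for all $j\ne l$. This forces $a=0$. Since $\sum_jc_j=E/2\ne0$, we get (i). In (ii) we get that $c'$ is a multiple of $c$, and comparing sums gives $c'=c$. Then $t'=\pm t$, which proves (ii).

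Otherwise we may assume $t_j=0$ for $j\ge3$. In the basis $(t_2,-t_1,0,\dots),\mathbf e_3,\dots,\mathbf e_d$, the form $B_\xi$ is diagonal with entries
$$(c_1+c_2)(1-c_1c_2),\ \pm1,\ \dots,\ \pm1 .$$
The first entry is nonzero, because $E\notin2\mathbb Z$ implies $c_1+c_2\notin\mathbb Z$. So the rank is $d-1$. This gives (i), and leaves only $d=2$ in (ii). In that case $\mathcal S$ is a centrally symmetric simple closed curve with nonvanishing curvature, and (ii) follows.

Now write the convolution at $\zeta$ as an integral over $\xi^1+\xi^2+\xi^3=\zeta$. By compactness it suffices to work near one triple. If one of its points is not on $\mathcal S$, that factor is bounded, and the integral is at most $C\|q\|_1^2\le C\log^2(1/\beta)$.

If all three points lie on $\mathcal S$, use coordinates $(e(\xi^1),e(\xi^2),y)$ with $y\in\mathbb R^{2d-2}$. We claim that, at the triple, the function $y\mapsto e(\xi^3)$ has either nonzero gradient or a Hessian of rank at least two.

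If the gradient vanishes, then $\nabla e(\xi^i)=\lambda_i\mathbf n$ for a common unit vector $\mathbf n$. By Lagrange multipliers, the Hessian is a nonzero multiple of
$$B_1(u)+B_2(v)+B_3(u+v),\qquad u,v\in\mathbf n^\perp,\qquad B_i=\lambda_i^{-1}B_{\xi^i}.$$
Suppose its rank is at most one. Then it equals $\pm(l(u)+l'(v))^2$ for linear forms $l,l'$. The mixed terms give $B_3(u,v)=\pm l(u)l'(v)$. By (i) and symmetry, $l$ and $l'$ are nonzero and proportional. Hence $B_i=k_il^2$ with $k_i\neq0$, and
$$k_1k_2+k_2k_3+k_3k_1=0 .$$
By (ii), $\xi^i=\pm\xi^1$, so $k_i=\pm k_1$. Three terms $\pm k_1^2$ cannot sum to zero. This proves the claim.

If the gradient is nonzero, use $e(\xi^3)$ as a coordinate. Otherwise, the Morse lemma with parameters writes $e(\xi^3)$ as $\pm y_1^2\pm y_2^2$ plus a function of the remaining variables and $\zeta$. In either case, the set $\{y:|e(\xi^3)-E|\le a\}$ has measure $O(a\log(1/a))$ for small $a$, uniformly in the parameters. The $y$-integral is therefore $O(\log^2(1/\beta))$. The other two coordinates contribute one logarithm each. ∎

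## 6. Comparison with the free model

Let $Q=Q_3$ and $b_x=s(x)^{1/4}Q^{1/2}\delta_x$. These vectors are real, and those belonging to different shells are orthogonal. We have
$$K:=Q^{1/2}G_\Lambda^{-1}Q^{1/2}=K_0+\sum_{x\in\Lambda}\omega_xb_xb_x^*$$
with $K_0$ deterministic.

Let $k=4$ if all third moments vanish, and $k=3$ otherwise. Define
$$\Theta v=\sum_x\langle b_x,v\rangle\,b_x\otimes b_x\otimes b_x,\qquad \varpi=\|\Theta\|^2+\Big\|\sum_x\|b_x\|^{2k-2}b_xb_x^*\Big\| .$$
Let $\mathsf g_n$ be the Gram matrix of $(b_x)_{x\in S_n\cap\Lambda}$, and let $\mathsf g_n^{\circ3}$ be its entrywise cube. Cubing a convolution kernel convolves its symbol three times. So for $x\in S_n$, (2) and Lemma 7 give
$$\|b_x\|^2\le Cg_3(n)^2s_n^{1/2}\log n,\quad \|\mathsf g_n\|\le Cg_3(n)^2s_n^{-1/2},\quad \|\mathsf g_n^{\circ3}\|\le Cg_3(n)^6s_n^{3/2}\log^4n .\tag{10}$$
Consequently
$$\|\Theta\|^2\le\sup_n\|\mathsf g_n\|\,\|\mathsf g_n^{\circ3}\|\le C\sup_{n\ge R}n^{8-18\alpha+24\varepsilon}\log^4n .$$
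If $k=4$, the second term of $\varpi$ obeys the same bound. If $k=3$, it is at most $C\sup_{n\ge R}n^{6-13\alpha+18\varepsilon}\log^2n$. Since $\alpha>\alpha_*$, we can fix $\varepsilon$ so small that, for large $R$,
$$\varpi\le\tau^{12},\qquad\text{where }\tau=R^{-16\varepsilon}.\tag{11}$$

Define the self-adjoint matrix
$$\mathbb K=\begin{pmatrix}0&K\\K^*&0\end{pmatrix}=A_*+\sum_x\omega_xA_x,\qquad A_x=b_xb_x^*\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
and let $\mathcal G=(\mathbb K-i\tau)^{-1}$. Let $\mathsf u$ and $\mathsf u'$ be the normalizations of $(Q^{1/2}\delta_{y_0},0)$ and $(0,Q^{1/2}\delta_{x_0})$. Then
$$(G_\Lambda)_{x_0y_0}=(Q_{x_0x_0}Q_{y_0y_0})^{1/2}\langle\mathsf u',\mathbb K^{-1}\mathsf u\rangle .\tag{12}$$
Fix an integer $p$ with $2p\varepsilon>d$, and put
$$\Phi_1=\operatorname{Tr}(\mathcal G\mathcal G^*)^p,\qquad \Phi_2=\operatorname{Tr}(\mathsf u\mathsf u'^*\mathcal G).$$
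Define $\mathbb K_{\rm fr}$ and $\Phi_j^{\rm fr}$ by replacing $\omega_x$ with $\ell_x+\ell_x^*$ and $\operatorname{Tr}$ with $\operatorname{Tr}\otimes\varphi$.

On the shell $S_n$ we have $Q=n^{2\varepsilon}Q_2$. Proposition 6 and the tracial Hölder inequality therefore give
$$\|\mathbb K_{\rm fr}^{-1}\|\le C,\qquad \Phi_1^{\rm fr}\le C\sum_xr(x)^{-2p\varepsilon}\le C .\tag{13}$$
The trace is not normalized, yet this bound is independent of $\Lambda$. This lets one fixed moment control all length scales at once.

**Proposition 8.** We have
$$\mathbb E\Phi_1\le C,\qquad |\mathbb E\Phi_2-\Phi_2^{\rm fr}|\le C\tau,\qquad \operatorname{Var}\Phi_2\le C\tau^2 .$$

*Proof.* A *word* means a product of copies of $\mathcal G$ and $\mathcal G^*$. Steps 1–3 prove the first two bounds for Gaussian $\omega$, by the interpolation of [BBH]. That method builds on Tropp's treatment of crossings [T].

*Step 1: interpolation.* Let $D_x$ be independent $N\times N$ diagonal matrices with independent standard Gaussian diagonal entries. Let $W_x$ be independent GUE matrices, normalized by $\mathbb E[W_xBW_x]=N^{-1}(\operatorname{Tr}B)1$. Put
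$$\mathbf D=\sum_xA_x\otimes D_x,\qquad \mathbf W=\sum_xA_x\otimes W_x,\qquad \mathbb K_t=A_*\otimes1+\sqrt t\,\mathbf D+\sqrt{1-t}\,\mathbf W .$$
Define $\Phi_j(\mathbb K_t)$ using $\operatorname{tr}=N^{-1}\operatorname{Tr}$ and $\mathsf P=\mathsf u\mathsf u'^*\otimes1$. Schatten norms below refer to $\operatorname{tr}$, so $\|\mathsf P\|_1=1$.

At $t=1$ the matrix is a direct sum of $N$ independent copies of $\mathbb K$, so $\mathbb E\Phi_j(\mathbb K_1)=\mathbb E\Phi_j$. By Voiculescu's theorem [V], the expected mixed moments of the $W_x$ converge to those of the $\ell_x+\ell_x^*$ as $N\to\infty$. The limiting spectral measures have compact support, so $\mathbb E\Phi_j(\mathbb K_0)\to\Phi_j^{\rm fr}$.

Let $\mathbf D',\mathbf W'$ be independent copies of $\mathbf D,\mathbf W$. Gaussian integration by parts gives
$$\tfrac d{dt}\mathbb E\Phi_j(\mathbb K_t)=\tfrac12\mathbb E\big[\partial_{\mathbf D'}^2\Phi_j-\partial_{\mathbf W'}^2\Phi_j\big],$$
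where $\partial$ denotes a directional derivative. This is a linear combination of boundedly many differences
$$\mathbb E\operatorname{tr}[\mathbf D'U\mathbf D'U']-\mathbb E\operatorname{tr}[\mathbf W'U\mathbf W'U'].\tag{14}$$
Here $U,U'$ are nonempty words. If $j=2$, one of them has $\mathsf P$ inserted.

The law of $\mathbb K_t$ is invariant under permutations of the basis of $\mathbb C^N$. So all $N$ diagonal blocks of $\mathbb EU$ are equal, and
$$\mathbb E[\mathbf D'(\mathbb EU)\mathbf D']=\sum_xA_x(\mathbb EU)_{11}A_x\otimes1=\mathbb E[\mathbf W'(\mathbb EU)\mathbf W'] .$$
Only the covariances between entries of $U$ and $U'$ therefore contribute to (14).

For a centered Gaussian vector $\xi$ with independent copies $\xi',\xi''$, the Gaussian covariance identity reads
$$\mathbb E[F_1F_2]-\mathbb EF_1\,\mathbb EF_2=\int_0^1\mathbb E\big[\partial_{\xi'}F_1(\xi)\,\partial_{\xi'}F_2(\lambda\xi+\sqrt{1-\lambda^2}\,\xi'')\big]d\lambda .$$
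Applying it bounds (14) by boundedly many averages of *crossing terms*
$$\big|\mathbb E\operatorname{tr}[\mathbf YU_1\mathbf Y'U_2\mathbf YU_3\mathbf Y'U_4]\big| .\tag{15}$$
Each of $\mathbf Y,\mathbf Y'$ is a copy of $\mathbf D$ or $\mathbf W$. They are independent of each other and of the $U_i$. Each $U_i$ is a nonempty word in the resolvent of a matrix distributed as $\mathbb K_t$. For $\Phi_1$, the total length of the four words is $2p+4$. For $\Phi_2$ it is $5$, and one word has $\mathsf P$ inserted.

*Step 2: crossings that contain $\mathbf W$.* Expand in matrix units of $\ell^2(\Lambda)\otimes\mathbb C^2$, and condition on the $U_i$. By cyclicity we obtain a sum, with a number of terms independent of $N$, of expressions
$$\mathbb E\operatorname{tr}[WB_1YB_2WB_3YB_4]=\mathbb E\big[\operatorname{tr}(B_1YB_2)\operatorname{tr}(B_3YB_4)\big].$$
The $B_i$ are $N\times N$ matrices bounded uniformly in $N$, and $Y$ is GUE or diagonal Gaussian. In both cases $\mathbb E|\operatorname{tr}(BY)|^2\le\|B\|^2/N$. These crossings thus tend to zero as $N\to\infty$, uniformly in $t$, with all other parameters fixed.

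*Step 3: crossings with two copies of $\mathbf D$.* We claim that for deterministic $U_i$ and $\sum_i1/p_i=1$,
$$\big|\mathbb E\operatorname{tr}[\mathbf DU_1\mathbf D'U_2\mathbf DU_3\mathbf D'U_4]\big|\le16\|\Theta\|^2\prod_i\|U_i\|_{p_i}.\tag{16}$$
By multilinear complex interpolation and cyclic symmetry, it suffices to treat the exponents $(\infty,\infty,\infty,1)$. By the singular value decomposition we may also take $U_4=vv'^*$.

Let $b_{xai}=b_x\otimes\mathbf e_a\otimes\mathbf e_i$ for $a\in\{1,2\}$ and $i\le N$. Then
$$A_x\otimes\mathbf e_i\mathbf e_i^*=b_{x1i}b_{x2i}^*+b_{x2i}b_{x1i}^*.$$
The expected unnormalized trace is thus a sum of 16 expressions
$$\sum_{x,i,y,l}\langle v',b_{x\cdot i}\rangle\langle b_{x\cdot i},U_1b_{y\cdot l}\rangle\langle b_{y\cdot l},U_2b_{x\cdot i}\rangle\langle b_{x\cdot i},U_3b_{y\cdot l}\rangle\langle b_{y\cdot l},v\rangle ,$$
where each dot stands for some fixed index in $\{1,2\}$. Since the $b$'s are real, each expression equals
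$$\langle\Theta'v',(U_1\otimes U_2^{\mathsf T}\otimes U_3)\,\Theta''v\rangle .$$
Here $\Theta'$ and $\Theta''$ are direct sums of $N$ copies of $\Theta$, composed with partial isometries. The expression is therefore bounded by $\|\Theta\|^2\|U_1\|\|U_2\|\|U_3\|\|v\|\|v'\|$. This proves (16).

A word of length $l+1$ satisfies $\|U\|_{2p/l}\le\tau^{-1}\Phi_1^{l/2p}$. Apply (16) to (15), and then Hölder's inequality in probability. For $\Phi_2$, give exponent $1$ to the word containing $\mathsf P$. As $N\to\infty$ we get
$$\big|\tfrac d{dt}\mathbb E\Phi_1\big|\le C\varpi\tau^{-4}\,\mathbb E\Phi_1+o(1),\qquad \big|\tfrac d{dt}\mathbb E\Phi_2\big|\le C\varpi\tau^{-5}+o(1).\tag{17}$$
Integrate and let $N\to\infty$. By (11) and (13), this proves the first two bounds in the Gaussian case.

*Step 4: bounded laws.* We use a Lindeberg-type argument (compare [BH]). Let $\partial_x=\partial/\partial\omega_x$, $B_x=b_x\otimes1_2$ and $\lambda_x=\|b_x\|^2/\tau$. By (11), $\lambda_x\le1$. For $\Phi=\Phi_1$ and $\Phi=\Phi_2$ respectively, set
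$$\Psi_x=\tau^{-1}\operatorname{Tr}\big(B_x^*|\mathcal G|^{2p}B_x\big),\qquad \Psi_x=\|B_x^*\mathcal G\mathsf u\|^2+\|B_x^*\mathcal G^*\mathsf u'\|^2 .$$
In both cases
$$|\partial_x^l\Phi|\le C\lambda_x^{l-1}\Psi_x\quad(1\le l\le4),\qquad |\partial_x\Psi_x|\le C\Psi_x .\tag{18}$$

For $\Phi_2$, this follows from $\partial_x\mathcal G=-\mathcal GA_x\mathcal G$ and $\|B_x^*\mathcal GB_x\|\le\lambda_x$.

For $\Phi_1$, each term of a derivative is bounded by a product of norms $\|B_x^*UB_x\|$, where $U$ is a word. If $U$ has length $a$, this norm is at most $\int|y-i\tau|^{-a}d\varsigma(y)$. Here $\varsigma(I)=\operatorname{Tr}(B_x^*1_I(\mathbb K)B_x)$ is a positive measure of mass $2\|b_x\|^2$. Hölder's inequality for $\varsigma$ collects all the powers into one integral, which gives (18).

By the second bound in (18), changing $\omega_x$ by a bounded amount changes $\Psi_x$ by a bounded factor.

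Now evaluate $\Phi$ at $\sqrt t\,\omega+\sqrt{1-t}\,\tilde\omega$, where $\tilde\omega$ is an independent standard Gaussian family. Then
$$\tfrac d{dt}\mathbb E\Phi=\tfrac12\sum_x\mathbb E\big[t^{-1/2}\omega_x\partial_x\Phi-\partial_x^2\Phi\big].$$
Taylor expand the $x$-th term in $\omega_x$. The first $k-1$ moments of $\omega_x$ match the Gaussian ones, so only a remainder involving $\partial_x^k\Phi$ survives. By (18),
$$\big|\tfrac d{dt}\mathbb E\Phi\big|\le C\,\mathbb E\sum_x\lambda_x^{k-1}\Psi_x .$$
By the definition of $\varpi$, the sum is at most $\varpi\tau^{-k}\Phi_1$ for $\Phi_1$, and at most $2\varpi\tau^{-k-1}$ for $\Phi_2$. So (17) holds for this interpolation too, without the $o(1)$ terms. The first two bounds follow for bounded laws.

*Step 5: the variance.* For every $v$,
$$\sum_x|\langle b_x,v\rangle|^4=\langle v\otimes v\otimes\bar v,\Theta v\rangle\le\|\Theta\|\|v\|^4 .$$
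Use the Poincaré inequality for Gaussian laws and the Efron–Stein inequality for bounded laws. Together with (18), they give
$$\operatorname{Var}\Phi_2\le C\,\mathbb E\sum_x\Psi_x^2\le C\|\Theta\|\tau^{-4}\le C\tau^2 .\qquad∎$$

## 7. Proof of Proposition 2

If $\|\mathbb K^{-1}\|>\tau^{-1/4}$, then $\Phi_1\ge(2\tau^{1/2})^{-p}$. Apply Proposition 8 with the inequalities of Markov and Chebyshev. With probability at least $1-C\tau^{1/2}$,
$$\|\mathbb K^{-1}\|\le\tau^{-1/4}\qquad\text{and}\qquad|\Phi_2-\Phi_2^{\rm fr}|\le C\tau^{1/2}.$$
On this event,
$$\|\mathcal G-\mathbb K^{-1}\|\le\tau\|\mathbb K^{-1}\|^2\le\tau^{1/2}.$$
By (13), the corresponding difference in the free model is at most $C\tau$. Now (12), its free analogue, and (9) give
$$\big|(G_\Lambda)_{x_0y_0}-\varphi\big((G_{\rm fr})_{x_0y_0}\big)\big|\le CR^{7\varepsilon}\tau^{1/2}=CR^{-\varepsilon}.$$
Combine this with Proposition 6 and let $\Lambda\uparrow\mathbb Z^d$. This proves Proposition 2, and with it Theorem 1. ∎
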